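# Counting Integer Points in Polyhedra Below the $n^{O(n)}$ Barrier

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the exact computation of $|\mathcal P\cap\mathbb Z^n|$ for a polytope $\mathcal P=\{x\in\mathbb R^n: Ax\le b\}$. Let $\Delta$ be the largest $n\times n$ sub-determinant of $A$, let $\nu$ bound the number of vertices, and put $L=1+\frac1n\log(\nu\Delta)$. Up to polynomial factors, we solve the problem in deterministic time $\nu^2\cdot O(L)^{4n}$ and in expected time $\nu\cdot O(L)^{2n}$. The method sums smooth functions over lattices and uses no decomposition into unimodular cones.

**The main consequences are as follows:**

1) For $O(n)$ inequalities with polynomially bounded coefficients and an arbitrary right-hand side, counting takes time $(\log n)^{O(n)}$. The previous bound was $n^{O(n)}$, even for coefficients in $\{0,\pm1\}$.

2) For an arbitrary matrix $A$, the integer solutions of $Ax=b$, $0\le x\le u$ can be counted in time $O(\log(\|u\|_\infty+2))^{2n}$.

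3) The bound $(\log n)^{O(n)}$ still holds for coefficients with $\log^2 n$ bits. There it is optimal up to the constant in the exponent, unless Subset-Sum has a sub-exponential algorithm.

**Keywords:** Integer Linear Programming, Counting Problem, Parametric Polyhedra, Sub-Determinants, Poisson Summation, Lattice Sparsification

## 1 Introduction

For more than three decades after Kannan's work [18], the best bound for deciding whether a polytope in $\mathbb R^n$ contains an integer point was $n^{O(n)}$. Reis & Rothvoss [23] reduced it to $(\log n)^{O(n)}$. Exact counting has not followed. To the best of our knowledge, no bound $n^{o(n)}$ is known even for $2n$ inequalities with coefficients in $\{0,\pm1\}$.

The same cost $n^{O(n)}$ appears in the parametric counting algorithm of Gribanov, Malyshev, Pardalos & Zolotykh [15], which is the starting point of this paper. We reduce it to $(\log n)^{O(n)}$.

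### 1.1 Main problem statement

Let $A\in\mathbb Z^{m\times n}$ have rank $n$, let $b\in\mathbb Q^m$, and assume that
$$\mathcal P=\{x\in\mathbb R^n: Ax\le b\}$$
is bounded. The task is to compute $|\mathcal P\cap\mathbb Z^n|$. In the parametric version, $b$ is an affine function of a vector $y$, and the count is requested for given values of $y$.

**Definition 1.** Let $\Delta$ be the maximum absolute value of an $n\times n$ sub-determinant of $A$. Let $\nu$ be the maximum number of vertices of $\{x:Ax\le b'\}$ over all $b'\in\mathbb Q^m$. Put
$$L=1+\frac{\log(\nu\Delta)}{n}.$$

Logarithms are binary, and running times count bit operations. The notation $O^*(\cdot)$ suppresses a polynomial of absolute degree in the input size $\phi$. The notation $O(L)^{n}$ means $(CL)^n$ for an absolute constant $C$.

### 1.2 Structure of this work

Section 2 states the results and describes the method. Section 3 compares them with known bounds, and Section 4 treats special cases. Section 5 collects the preliminaries. Section 6 gives the summation algorithm and proves Theorem 2. Section 7 proves the main Theorem 1. The reduction from Subset-Sum is in Appendix A.

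### 1.3 Survey on the known algorithms

Barvinok's algorithm [4, 5] is polynomial for fixed $n$. Its complexity is $\nu\cdot2^{O(n)}\cdot(\log\Delta)^{n\ln n}$, see [15]. Another algorithm that is polynomial in fixed dimension was recently given by Xin & Zhang [27].

A second line of work aims at polynomial dependence on $\Delta$. Gribanov, Shumilov, Malyshev & Zolotykh [16] obtained $O(\nu^2n^4\Delta^3)$ operations, and Dakhno et al. [13] saved a factor of $n$. The paper [15] extends this approach to parametric polyhedra. For systems $Ax=b$, $x\ge0$ with $k$ equations, Dadush, Dürr, Hamm, Schmidt & Węgrzycki [9] give the bound $O^*\bigl(O(n\|A\|_{\max})^k\bigr)$.

A dense matrix with entries $\pm1$ can have $\Delta=n^{\Omega(n)}$. On such inputs, all the bounds above are at least $n^{\Omega(n)}$. The same would be true of any bound $(\log\Delta)^{\Omega(n)}$, so a smaller exponent in Barvinok's theorem would not help. What is needed is to replace $\log\Delta$ by $(\log\Delta)/n$.

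The work closest in spirit is due to Dadush, Eisenbrand & Rothvoss [10]. They solve integer programs $Ax=b$, $0\le x\le u$ by $\prod_iO(\log u_i+1)$ calls to approximate integer programming, one call per dyadic box. An approximate call can find a solution, but it does not count the solutions in the box.

## 2 New approach: smooth dyadic decomposition

The main theorem is the following.

**Theorem 1.** *The number $|\mathcal P\cap\mathbb Z^n|$ can be computed*

1. *by a deterministic algorithm in time $O^*\bigl(\nu^2\cdot O(L)^{4n}\bigr)$;*
2. *by a zero-error randomized algorithm in expected time $O^*\bigl(\nu\cdot O(L)^{2n}\bigr)$.*

If the variables have explicit bounds, the sub-determinants play no role.

**Theorem 2.** *Let $A$ be any integer matrix with $n$ columns, let $b$ be an integer vector, and let $u\in\mathbb Z^n_{\ge0}$. Put $K=\frac1n\sum_i\log(u_i+2)$. The integer solutions of $Ax=b$, $0\le x\le u$ can be counted in deterministic time $O^*\bigl(O(K)^{2n}\bigr)$.*

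The third result limits further improvement.

**Theorem 3.** *Consider a Subset-Sum instance with $N$ items, whose weights and target are non-negative integers of $O(N)$ bits. Let $1\le t\le N/2$ be an integer. In deterministic time $2^{O(t+N/t)}\operatorname{poly}(N)$, its number of solutions can be written as a linear combination of $2^{O(N/t)}$ numbers $|\mathcal P_i\cap\mathbb Z^n|$. Here $n=\Theta(N/t)$, and each $\mathcal P_i$ is a polytope given by at most $2n$ inequalities with integer coefficients of $O(4^t\log N)$ bits.*

The algorithms have three ingredients.

1. We write the indicator of $\mathbb Z_{\ge0}$ as a telescoping sum, with one piece for each dyadic scale. Every piece decays like a Gaussian, and so does its Fourier transform.
2. We show that a product of $n$ such pieces can be summed over any lattice, to $B$ binary digits, in time $O(B/n)^n$. This is Theorem 4. The running time does not depend on how many lattice points contribute to the sum.
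3. A direct application to the vertex cones of $\mathcal P$ would need too many scales and too many digits. Instead, we compute the count modulo primes, using sums twisted by a character. For a suitable character, $L^{O(n)}$ products and $nL^{O(1)}$ digits suffice.

**Origin of the ideas.** Dyadic boxes come from [10]. Gaussian smoothing with Poisson summation was applied to polytopes by Diaz & Robins [14], and dyadic Fourier decompositions by Skriganov [25].

Lemma 3 is the greedy construction of Rogers [24], with an argument from [17]. Lattice sparsification as an algorithmic tool goes back to Dadush & Kun [11].

Removing poles by roots of unity is familiar from the work of Cassou-Noguès [8]. We choose the character as in the component-by-component construction of lattice rules [26].

Appendix A uses continued fractions with prescribed residues, as do Nguyen & Pak [21], and a reciprocity computation of the kind found in [19].

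## 3 Brief review of the obtained results

**Non-parametric counting.** Table 1 omits polynomial factors. Its middle column refers to $O(n)$ constraints with $\|A\|_{\max}\le\operatorname{poly}(n)$.

| General bound | Bounded coefficients | Source |
|---|---|---|
| $\nu\cdot2^{O(n)}(\log\Delta)^{n\ln n}$ | $n^{O(n\log n)}$ | [4, 5] |
| $\nu^2\Delta^3$ | $n^{O(n)}$ | [13, 16] |
| $O(n\Vert A\Vert_{\max})^k$, for $k$ equations | $n^{O(n)}$ | [9] |
| $\nu\cdot O(L)^{2n}$ | $(\log n)^{O(n)}$ | this work |

*Table 1: Comparison of counting algorithms*

**Parametric counting.** The vector $b$ enters Theorem 1 only through the polynomial factor. Hence each value of a parametric counting function can be computed within the same bounds. No chamber decomposition is needed, and the number of parameters is arbitrary.

In the compiler analysis scenario of [15], we have $m=O(n)$, bounded coefficients and a fixed number of parameters. The algorithm of [15] spends $n^{O(n)}$ on preprocessing and then $2^{O(n)}$ per query. Ours spends $(\log n)^{O(n)}$ per query and has no preprocessing.

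**What remains open.** The factor $\nu$ is still present, so dense systems with $n^{1+\varepsilon}$ inequalities may still cost $n^{O(n)}$. Theorem 3 needs coefficients of super-polynomial magnitude to exclude a $2^{O(n)}$ bound. We do not know whether that bound is possible for $m=O(n)$ and entries in $\{0,\pm1\}$.

## 4 The computational complexity for special cases

### 4.1 Polyhedra with bounded coefficients

**Corollary 1.** *The number $|\mathcal P\cap\mathbb Z^n|$ can be computed in deterministic time*
$$O^*\Bigl(\bigl(m/n+\log(2n\|A\|_{\max})\bigr)^{O(n)}\Bigr).$$
*This is $O^*\bigl((\log n)^{O(n)}\bigr)$ if $m\le n\log^{O(1)}n$ and the entries of $A$ have $\log^{O(1)}n$ bits.*

*Proof.* Substitute $\nu\le\binom mn\le(em/n)^n$ and Hadamard's bound $\Delta\le(\sqrt n\,\|A\|_{\max})^n$ into Theorem 1. ∎

### 4.2 Polyhedra in the standard form

**Corollary 2.** *Let $A\in\mathbb Z^{k\times n}$ have rank $k$, and let its $k\times k$ sub-determinants be at most $\Delta$ in absolute value. If $\{x\ge0: Ax=b\}$ is bounded, its integer points can be counted in deterministic time $O^*\bigl((2+\frac{\log\Delta}{n})^{O(n)}\bigr)$.*

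*Proof.* Assume that $d=n-k\ge1$ and that $Ax=b$ has integer solutions, since the other cases are trivial. Write these solutions as $x_0+Gz$, $z\in\mathbb Z^d$, where the columns of $G$ form a basis of the integer kernel of $A$. Up to sign, the maximal minors of $G$ are the complementary minors of $A$ divided by their gcd.

Apply Theorem 1 to $-Gz\le x_0$. Here $\nu\le2^n$, and $(1+a/d)^d\le(1+a/n)^n$ for all $a\ge0$. ∎

For example, the solutions of an unbounded knapsack equation with $n$ positive weights of $n\log^{O(1)}n$ bits can be counted in time $O^*\bigl((\log n)^{O(n)}\bigr)$, for any target.

### 4.3 Optimality of the bounds

**Corollary 3.** *Consider polytopes with $m\le2n$ whose data have at most $\log^2n$ bits per entry. Suppose that, for every $\varepsilon>0$, their integer points can be counted in time $O^*\bigl((\log n)^{\varepsilon n}\bigr)$. Then, for every $\varepsilon>0$, Subset-Sum with $N$ items of $O(N)$ bits can be solved in time $O(2^{\varepsilon N})$.*

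*Proof.* Use Theorem 3 with $t=\lfloor\frac14\log\log N\rfloor$. For large $N$, the coefficients have $O(\log^{3/2}N)\le\log^2n$ bits. There are $2^{o(N)}$ calls, and each costs $2^{O(\varepsilon N)}$. ∎

We know of no sub-exponential algorithm for Subset-Sum. Corollary 3 does not rely on the Exponential Time Hypothesis, a refutation of which has been announced [22].

## 5 Preliminaries

All lattices are rational and have full rank. We write $\Lambda^*$ for the dual of $\Lambda$ and $\mathbb B$ for the Euclidean unit ball. For a function $F$ and a countable set $S$, put $F(S)=\sum_{y\in S}F(y)$.

We also use the notation
$$\mathrm e(s)=e^{2\pi is},\qquad \rho(x)=e^{-\pi\|x\|^2},\qquad \|s\|_{\mathbb Z}=\operatorname{dist}(s,\mathbb Z).$$
For $k\in\mathbb Z^n_{\ge0}$, let $|k|=\sum_ik_i$ and $D_k=\operatorname{diag}(2^{k_1},\dots,2^{k_n})$.

### 5.1 Algorithmic tools

We use the following deterministic algorithms.

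- **(A1)** A lattice vector closest to a given rational point can be found in time $O^*(2^{O(n)})$ [20].
- **(A2)** If a ball contains $M$ points of a lattice coset, they can be listed in time $O^*\bigl(2^{O(n)}(M+1)\bigr)$ [12].
- **(A3)** If every vertex of a polytope satisfies exactly $n$ of its inequalities with equality, the vertices can be listed in polynomial time per vertex [2].

### 5.2 Gaussian sums and characters

The next estimates are standard, see Banaszczyk [3].

**Lemma 1.** *For every lattice $\Lambda\subset\mathbb R^n$ and every $t\in\mathbb R^n$:*

1. *$\rho(t+\Lambda)\le\rho(\Lambda)=\rho(\Lambda^*)/\det\Lambda$;*
2. *$\rho(\Lambda/s)\le s^n\rho(\Lambda)$ for $s\ge1$;*
3. *$\rho\bigl((t+\Lambda)\setminus R\mathbb B\bigr)\le4^{-R^2}\rho(\Lambda)$ for $R\ge\sqrt n$.*

*In particular, $\rho(\Lambda)\le\frac43\rho(\Lambda\cap R\mathbb B)$ for $R\ge\sqrt n$.*

*Proof.* Poisson summation gives $\rho(t+\Lambda)=\frac1{\det\Lambda}\sum_{\xi\in\Lambda^*}\mathrm e(\langle\xi,t\rangle)\rho(\xi)$, which proves the first claim. The second follows from the first and $\rho(s\Lambda^*)\le\rho(\Lambda^*)$.

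If $\|x\|>R$, then $\rho(x)\le8^{-R^2}\rho(x/2)$. Also, $\rho((t+\Lambda)/2)\le2^n\rho(\Lambda)$ and $2^n\le2^{R^2}$. This proves the third claim. ∎

We will use the value $\rho(\mathbb Z)<1.1$.

For a summable function $F$ on $\mathbb Z^n$, let $\widetilde F(\xi)=\sum_yF(y)\,\mathrm e(-\langle\xi,y\rangle)$. Let $M\in\mathbb Z^{n\times n}$ be non-singular, $t\in\mathbb Z^n$ and $\eta\in\mathbb R^n$. Then
$$\sum_{x\in\mathbb Z^n}\mathrm e(\langle\eta,x\rangle)\,F(t-Mx)=\frac1{|\det M|}\sum_{\xi\in M^{-\top}(\eta+\mathbb Z^n)/\mathbb Z^n}\mathrm e(\langle\xi,t\rangle)\,\widetilde F(\xi).\tag{1}$$
Indeed, the average of $\mathrm e(\langle\xi,t-y\rangle)$ over these $|\det M|$ classes $\xi$ equals $\mathrm e(\langle\eta,x\rangle)$ if $t-y=Mx$ with $x\in\mathbb Z^n$. Otherwise it equals zero.

### 5.3 The dyadic decomposition of a half-line

**Definition 2.** Let $k\in\mathbb Z_{\ge0}$. A function $f:\mathbb Z\to\mathbb R$ has *level $k$ and center $w$* if, for all $y\in\mathbb Z$ and $\xi\in\mathbb R$,
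$$|f(y)|\le3\rho\Bigl(\frac{y-w}{2^{k+1}}\Bigr),\qquad|\widetilde f(\xi)|\le3\cdot2^k\rho\bigl(2^k(\xi+\mathbb Z)\bigr).$$

Integer translations and changes of sign preserve the level. The numbers $|\xi+j|$, $j\in\mathbb Z$, form two sequences, each termwise at least $\|\xi\|_{\mathbb Z},\|\xi\|_{\mathbb Z}+1,\dots$. Since $\rho(a+a')\le\rho(a)\rho(a')$ for $a,a'\ge0$, a function of level $k$ satisfies
$$|\widetilde f(\xi)|\le7\cdot2^k\rho\bigl(2^k\|\xi\|_{\mathbb Z}\bigr).\tag{2}$$

Let $\Phi(s)=\int_{-\infty}^s\rho$. Let $h_0$ be the indicator of $\mathbb Z_{\ge0}$, and define
$$h_k(y)=\Phi\bigl(2^{-k}(y+\tfrac12)\bigr)\quad(k\ge1),\qquad g_k=h_k-h_{k+1}\quad(k\ge0).$$
These functions can be evaluated to $B$ digits in time polynomial in $B$, $k$ and the size of $y$.

**Lemma 2.**

1. *The function $\rho(2^{-k}y)$ has level $k$ and center $0$.*
2. *The function $g_k$ has level $k$ and center $-\frac12$.*
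3. *Let $u\ge0$ and $l\ge1$ be integers with $u+1\le2^l$. Then $v(y)=h_l(y)-h_l(y-u-1)$ has level $l$ and center $u/2$.*
4. *If $\xi\notin\mathbb Z$, then $\sum_{k\ge0}\widetilde g_k(\xi)=1/(1-\mathrm e(-\xi))$, and the series converges absolutely.*

*Proof.* (1) By Poisson summation, the transform equals $2^k\rho(2^k(\xi+\mathbb Z))$.

(2) We have $\Phi(-s)\le\frac12\rho(s)$ for $s\ge0$. Hence, for every $k\ge0$,
$$|g_k(y)|\le\Phi\bigl(-2^{-k-1}|y+\tfrac12|\bigr)\le\tfrac12\rho\bigl(2^{-k-1}(y+\tfrac12)\bigr).$$
For $k=0$, Lemma 1 now gives $|\widetilde g_0(\xi)|\le\rho(\mathbb Z)<3\rho(\frac12)\le3\rho(\xi+\mathbb Z)$.

For $k\ge1$, we have $g_k(y)=\omega(2^{-k}(y+\frac12))$ with $\omega(s)=\Phi(s)-\Phi(s/2)$. The Fourier transform of $\omega$ on $\mathbb R$ is
$$\widehat\omega(\xi)=\frac{\rho(\xi)-\rho(2\xi)}{2\pi i\xi}=\rho(\xi)\,\frac{1-e^{-3\pi\xi^2}}{2\pi i\xi}.$$
Since $1-e^{-z}\le\sqrt z$, we get $|\widehat\omega|\le\rho$. Poisson summation gives the required bound on $\widetilde g_k$.

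(3) We have $v(y)=2^{-l}\int_{-1/2}^{u+1/2}\rho(2^{-l}(y-w))\,dw$. Therefore
$$|\widetilde v(\xi)|\le(u+1)\,\rho\bigl(2^l(\xi+\mathbb Z)\bigr).\tag{3}$$
To bound $v$ itself, use the inequality $\rho(a-a')\le e^{\pi a'^2/3}\rho(a/2)$ with $a=2^{-l}(y-u/2)$ and $a'=2^{-l}(w-u/2)$. Here $|a'|\le\frac12$.

(4) Absolute convergence follows from (2). We have $\sum_{k<l}g_k=h_0-h_l$. The difference $h_0(y)-h_0(y-1)$ is the indicator of $\{0\}$. Thus
$$(1-\mathrm e(-\xi))\sum_{k<l}\widetilde g_k(\xi)=1-\widetilde v(\xi),$$
where $v$ is the function of part 3 with $u=0$. By (3), $\widetilde v(\xi)\to0$ as $l\to\infty$. ∎

## 6 Summation over a lattice and a proof of Theorem 2

### 6.1 Filling the holes of a lattice

**Lemma 3.** *Given a lattice $\Gamma$ and an integer $R\ge1$, one can find, in deterministic time $O^*(2^{O(n)})$, a lattice $\Gamma'\supseteq\Gamma$ such that $\Gamma'\cap R\mathbb B=\Gamma\cap R\mathbb B$ and the covering radius of $\Gamma'$ is at most $2R$.*

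*Proof.* Start with $\Gamma'=\Gamma$. Using (A1), look among the $2^n$ classes of $\frac12\Gamma'/\Gamma'$ for a point $z$ with $\operatorname{dist}(z,\Gamma')>R$. If there is one, replace $\Gamma'$ by the lattice $\Gamma'\cup(z+\Gamma')$, and repeat.

All new points have norm greater than $R$. Hence the minimum distance of $\Gamma'$ stays at least $\min\{R,\lambda_1(\Gamma)\}$. Each step halves the determinant, so Minkowski's theorem bounds the number of steps by a polynomial. Bases in Hermite normal form then have polynomial size.

Let $r$ be the final covering radius. Every point of $\mathbb R^n$ is within $r/2$ of $\frac12\Gamma'$, and every point of $\frac12\Gamma'$ is within $R$ of $\Gamma'$. Thus $r\le r/2+R$. ∎

### 6.2 The summation algorithm

**Theorem 4.** *Let $F(y)=\prod_{i=1}^nf_i(y_i)$, where $f_i$ has level $k_i$ and a given rational center $w_i$, and can be evaluated to any number of digits in polynomial time. Let $\Lambda\subseteq\mathbb Z^n$ be a lattice, $t\in\mathbb Z^n$, and let $B\ge n+|k|$ be an integer.*

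*Then $F(t+\Lambda)$ can be computed with error at most $2^{-B}$ by a deterministic algorithm. The running time is $O(B/n)^n$ times a polynomial in $B$ and the input size.*

*Proof.* Put $D=D_k$, $V=\det D=2^{|k|}$ and $R=\lceil2\sqrt B\rceil$. Apply Lemma 3 to $\Gamma=D\Lambda^*$. The resulting lattice has the form $\Gamma'=D(\Lambda')^*$ for a sub-lattice $\Lambda'\subseteq\Lambda$. Let $I$ be the index of $\Lambda'$ in $\Lambda$, and let
$$Y=\{y\in t+\Lambda':\ \|D^{-1}(y-w)\|\le2R\}.$$
The algorithm lists $Y$ by (A2) and outputs $I\cdot F(Y)$, evaluated with error at most $2^{-B-1}$. Note that $\log I$ is polynomially bounded.

**A common bound.** By Lemma 1(1), we can define
$$\Theta:=\frac V{\det\Lambda}\,\rho(\Gamma')=I\cdot\rho(D^{-1}\Lambda').$$
The lattices $\Gamma'$ and $\Gamma$ agree on $R\mathbb B$, so $\rho(\Gamma')\le\frac43\rho(\Gamma)$. Hence
$$\Theta\le\tfrac43\rho(D^{-1}\Lambda)\le\tfrac43\rho(D^{-1}\mathbb Z^n)\le\tfrac43\cdot1.1^n\,V.$$

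**The error of passing to $\Lambda'$.** Apply (1) with $\eta=0$ to bases of $\Lambda$ and $\Lambda'$. The terms with $\xi\in\Lambda^*$ cancel, and we obtain
$$|F(t+\Lambda)-I\cdot F(t+\Lambda')|\le\frac1{\det\Lambda}\sum_{\xi\in((\Lambda')^*\setminus\Lambda^*)/\mathbb Z^n}|\widetilde F(\xi)|\le\frac{3^nV}{\det\Lambda}\,\rho(\Gamma'\setminus\Gamma).$$
The set $\Gamma'\setminus\Gamma$ lies outside $R\mathbb B$. By Lemma 1(3), this error is at most $3^n4^{-R^2}\Theta$.

**The error of truncation.** We have $|F(y)|\le3^n\rho\bigl(\frac12D^{-1}(y-w)\bigr)$. By Lemma 1(3) and 1(2),
$$I\cdot|F(t+\Lambda')-F(Y)|\le I\cdot3^n4^{-R^2}\rho\bigl(\tfrac12D^{-1}\Lambda'\bigr)\le6^n4^{-R^2}\Theta.$$
The two errors sum to at most $4\cdot8^nV4^{-R^2}\le2^{2+3B-8B}\le2^{-B-1}$.

**The size of $Y$.** Put $s=2R/\sqrt n$. Every $y\in Y$ satisfies $\rho(D^{-1}(y-w)/s)\ge e^{-\pi n}$. By Lemma 1(1),
$$|Y|\le e^{\pi n}\rho(D^{-1}\Lambda'/s)=e^{\pi n}s^n\det(\Gamma')\,\rho(s\Gamma').$$
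Since $\sqrt n/s\le R$, the last claim of Lemma 1 gives $\rho(s\Gamma')\le\frac43|\Gamma'\cap R\mathbb B|$.

The Voronoi cells of the points of $\Gamma'\cap R\mathbb B$ lie in $3R\mathbb B$, because the covering radius is at most $2R$. Therefore
$$\det(\Gamma')\,|\Gamma'\cap R\mathbb B|\le\operatorname{vol}(3R\mathbb B)=O(R/\sqrt n)^n.$$
Altogether, $|Y|=O(R^2/n)^n=O(B/n)^n$. ∎

### 6.3 Proof of Theorem 2

Choose an integer $Q$ larger than $\|Ax-b\|_\infty$ for all $x$ in the box $0\le x\le u$. Inside the box, $Ax=b$ is equivalent to $Ax\equiv b\pmod Q$. The integer solutions of this congruence form either the empty set or a coset $t+\Lambda$ of a full-rank lattice. The Hermite normal form finds this coset in polynomial time.

Put $l_i=\lceil\log(u_i+2)\rceil$. The indicator of $\{0,\dots,u_i\}$ equals
$$h_0(y)-h_0(y-u_i-1)=\sum_{k<l_i}\bigl(g_k(y)-g_k(y-u_i-1)\bigr)+\bigl(h_{l_i}(y)-h_{l_i}(y-u_i-1)\bigr).$$
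By Lemma 2, this is a sum of $2l_i+1$ functions of level at most $l_i$.

Multiplying over $i$, we write the indicator of the box as a sum of $\prod_i(2l_i+1)\le(5K)^n$ products. Each product has total level at most $2nK$. Sum each of them over $t+\Lambda$ by Theorem 4, with $B=O(nK)$ so large that the total error is below $\frac12$. Rounding gives the exact count. The total time is $O^*\bigl((5K)^n\cdot O(K)^n\bigr)$. ∎

## 7 Proof of the main theorem

Denote $\mathcal N=|\mathcal P\cap\mathbb Z^n|$. We may assume that $\mathcal P$ is non-empty.

Replace $b$ by $\lfloor b\rfloor$, and add $\varepsilon^i$ to the $i$-th right-hand side, for a small $\varepsilon>0$ of polynomial size. This standard perturbation keeps the same integer points and makes the system non-degenerate. If the new polytope is empty, then $\mathcal N=0$. Otherwise, we list its vertex bases $\mathcal B$ by (A3).

From now on, $b$ is the rounded integer vector, and sums over $\mathcal B$ run over this list. Put $\delta_{\mathcal B}=|\det A_{\mathcal B}|$. The algorithm takes the length of the list for $\nu$, and $\max\delta_{\mathcal B}$ for $\Delta$. This can only decrease both parameters.

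Brion's theorem [6] says that the generating function of a rational polytope is the sum of the rational generating functions of its vertex cones. The integer points of the cone at $\mathcal B$ are given by $b_{\mathcal B}-A_{\mathcal B}x\in\mathbb Z^n_{\ge0}$.

Apply the computation (1) to the indicator of $\mathbb Z^n_{\ge0}$, with a complex $\eta$ for which the geometric series converge. This yields the formula of Brion & Vergne [7]:
$$\sum_{x\in\mathcal P\cap\mathbb Z^n}\mathrm e(\langle\eta,x\rangle)=\sum_{\mathcal B}\frac1{\delta_{\mathcal B}}\sum_{\xi\in A_{\mathcal B}^{-\top}(\eta+\mathbb Z^n)/\mathbb Z^n}\frac{\mathrm e(\langle\xi,b_{\mathcal B}\rangle)}{\prod_i(1-\mathrm e(-\xi_i))}.\tag{4}$$
It is an identity of meromorphic functions of $\eta$. In particular, it holds at every real $\eta$ for which no denominator vanishes.

### 7.1 Dealing with a fixed prime

Let $p$ be a prime and $c\in\{0,\dots,p-1\}^n$. Below, $[\cdot]$ equals $1$ if the condition holds and $0$ otherwise. Define
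$$\chi_c(x)=\sum_{j=1}^{p-1}\mathrm e\Bigl(\frac{j\langle c,x\rangle}p\Bigr)=p\cdot[\,p\mid\langle c,x\rangle\,]-1,\qquad X_{\mathcal B}=\bigcup_{j=1}^{p-1}A_{\mathcal B}^{-\top}\Bigl(\frac{jc}p+\mathbb Z^n\Bigr).$$
The union is taken with multiplicities, which matters only for $c=0$. It consists of $(p-1)\delta_{\mathcal B}$ cosets of $\mathbb Z^n$. The integer $T=\chi_c(\mathcal P\cap\mathbb Z^n)$ satisfies
$$\mathcal N\equiv-T\pmod p.$$

**Definition 3.** The vector $c$ is *$H$-good* if $\prod_i\|\xi_i\|_{\mathbb Z}\ge2^{-H}$ for all $\mathcal B$ and all $\xi\in X_{\mathcal B}$.

**Lemma 4.** *Let $H\ge n+\log(\nu p)$ be a polynomially bounded integer. Given an $H$-good vector $c$, one can compute $\mathcal N\bmod p$ in deterministic time $O^*\bigl(\nu\cdot O(H/n)^{2n}\bigr)$.*

*Proof.* No point of $X_{\mathcal B}$ has an integer coordinate. So we can sum (4) over $\eta=jc/p$, $1\le j<p$, and expand each factor by Lemma 2(4). With $G_k(y)=\prod_ig_{k_i}(y_i)$, this gives $T=\sum_{\mathcal B}\sum_{k\in\mathbb Z^n_{\ge0}}T_{\mathcal B,k}$, where
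$$T_{\mathcal B,k}=\frac1{\delta_{\mathcal B}}\sum_{\xi\in X_{\mathcal B}/\mathbb Z^n}\mathrm e(\langle\xi,b_{\mathcal B}\rangle)\,\widetilde G_k(\xi)=\sum_{x\in\mathbb Z^n}\chi_c(x)\,G_k(b_{\mathcal B}-A_{\mathcal B}x).\tag{5}$$
The second equality is (1).

**Terms with $|k|>2H$.** Let $\xi\in X_{\mathcal B}$. By the inequality of arithmetic and geometric means,
$$\sum_i4^{k_i}\|\xi_i\|_{\mathbb Z}^2\ge n\,4^{(|k|-H)/n}\ge n\,2^{|k|/n}\ge2|k|.$$
The last step uses $|k|/n\ge2$. Since $e^{2\pi}>2^9$, the bound (2) gives $|\widetilde G_k(\xi)|\le7^n2^{-8|k|}$. Hence $|T_{\mathcal B,k}|\le p\,7^n2^{-8|k|}$.

At most $2^{r+n}$ vectors $k$ have $|k|=r$. So these terms contribute, in absolute value, at most
$$\nu p\,14^n\sum_{r>2H}2^{-7r}\le\nu p\,14^n\,2^{-14H}<\tfrac18.$$

**Terms with $|k|\le2H$.** For each base there are $\binom{2H+n}n$ such terms. This number is $O(H/n)^n$, and it is at most $2^{3H}$.

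By the last expression in (5), each term equals $p\,G_k(b_{\mathcal B}+\Lambda_1)-G_k(b_{\mathcal B}+\Lambda_0)$, where
$$\Lambda_0=A_{\mathcal B}\mathbb Z^n,\qquad\Lambda_1=A_{\mathcal B}\{x\in\mathbb Z^n:p\mid\langle c,x\rangle\}.$$
Compute both sums by Theorem 4 with $B=4H+4$. The total error is at most $\nu(p+1)2^{3H-B}\le\frac18$. Rounding gives $T$ exactly. ∎

### 7.2 How to find a good vector?

Assume that $p>8n\nu$, and put
$$J=\lceil\log(p\Delta)\rceil,\qquad\lambda=\Bigl\lceil\frac J{\log p}\Bigr\rceil,\qquad H=n+2\lambda\bigl\lceil\log\bigl(8\nu p\Delta(256\lambda)^n\bigr)\bigr\rceil.\tag{6}$$
Note that $\lambda\le3+\log\Delta/\log p$ and $H\ge n+\log(\nu p\Delta)$.

Write the $i$-th column of $A_{\mathcal B}^{-1}$ as $u_{\mathcal B,i}/r_{\mathcal B,i}$, where $u_{\mathcal B,i}$ is a primitive integer vector and $r_{\mathcal B,i}>0$. Then $r_{\mathcal B,i}$ is an integer dividing $\delta_{\mathcal B}$. Let $\mathcal K=\{k\in\{0,\dots,J\}^n:|k|=H-n\}$, and define
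$$\Psi(c)=\sum_{\mathcal B}\sum_{i=1}^n[\,p\mid\langle u_{\mathcal B,i},c\rangle\,]+2^{5n}\sum_{\mathcal B}\sum_{k\in\mathcal K}\rho(D_kX_{\mathcal B}).$$

**Lemma 5.**

1. *If $\Psi(c)<1$, then $c$ is $H$-good.*
2. *For a uniformly random $c$, we have $\mathbb E\,\Psi(c)\le\frac14$.*
3. *For given $c_1,\dots,c_s$, where $0\le s\le n$, the conditional expectation of $\Psi$ can be computed with error at most $\frac1{8n}$ in deterministic time $O^*\bigl(\nu\cdot O(H/n)^{2n}\bigr)$.*

*Proof.* (1) The first sum in $\Psi$ must vanish. Let $\xi=A_{\mathcal B}^{-\top}\eta\in X_{\mathcal B}$. Then $p\,r_{\mathcal B,i}\,\xi_i=\langle u_{\mathcal B,i},p\eta\rangle$ is an integer not divisible by $p$. Thus $\|\xi_i\|_{\mathbb Z}\ge1/(p\Delta)$ for all $i$.

Suppose that $\prod_i\|\xi_i\|_{\mathbb Z}<2^{-H}$. After an integer translation, we have $|\xi_i|=\|\xi_i\|_{\mathbb Z}$ for all $i$. The integers $k_i'=\lfloor\log(1/|\xi_i|)\rfloor$ lie in $[0,J]$ and sum to at least $H-n$.

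Choose $k\in\mathcal K$ with $k\le k'$. Then $\|D_k\xi\|^2\le n$, so $\Psi(c)\ge2^{5n}e^{-\pi n}>1$. This is a contradiction.

(2) Primitive vectors are non-zero modulo $p$. So the first sum has expectation $n\nu/p\le\frac18$.

For each $j$, the vector $jc$ is uniform modulo $p$. The lattice $A_{\mathcal B}^{-\top}\mathbb Z^n$ consists of $\delta_{\mathcal B}$ cosets of $\mathbb Z^n$. Using Lemma 1(1) and $\rho(a\mathbb Z)\le1+1/a$, we obtain
$$\mathbb E\,\rho(D_kX_{\mathcal B})=\frac{p-1}{p^n}\,\rho\bigl(\tfrac1pD_kA_{\mathcal B}^{-\top}\mathbb Z^n\bigr)\le p\Delta\prod_i\Bigl(\frac1p+2^{-k_i}\Bigr)\le p\Delta\,2^n\,2^{-|k|/\lambda}.$$
The last step uses $1/p\le2^{-J/\lambda}\le2^{-k_i/\lambda}$. Further,
$$\sum_{k\in\mathcal K}2^{-|k|/\lambda}\le2^{-\frac{H-n}{2\lambda}}\sum_{k\in\mathbb Z^n_{\ge0}}2^{-\frac{|k|}{2\lambda}}\le2^{-\frac{H-n}{2\lambda}}(4\lambda)^n.$$
So the second term of $\Psi$ has expectation at most $\nu p\Delta(256\lambda)^n2^{-(H-n)/(2\lambda)}$. By (6), this is at most $\frac18$.

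(3) The conditional probability that $p\mid\langle u_{\mathcal B,i},c\rangle$ is $0$, $1$ or $1/p$, and it is easy to decide which.

For the second term, apply (1) to $F(y)=\rho(D_k^{-1}y)$ with $t=0$. This gives
$$\rho(D_kX_{\mathcal B})=\delta_{\mathcal B}\,2^{-|k|}\sum_{x\in\mathbb Z^n}\chi_c(x)\,\rho(D_k^{-1}A_{\mathcal B}x).$$
The conditional expectation of $\chi_c(x)$ is zero unless $p$ divides all of $x_{s+1},\dots,x_n$. If it does, the expectation equals $p\cdot[\,p\mid c_1x_1+\dots+c_sx_s\,]-1$.

Hence each pair $(\mathcal B,k)$ requires two sums of $F$ over sub-lattices of $\mathbb Z^n$. Theorem 4 applies to them by Lemma 2(1). We have $|\mathcal K|\le\binom Hn=O(H/n)^n$, and the absolute values of all coefficients add up to $2^{O(H)}$. So $B=O(H)$ digits suffice. ∎

### 7.3 What is the total running time?

By Cramer's rule, $\mathcal N<2^\beta$ for a known integer $\beta=\operatorname{poly}(\phi)$. We compute $\mathcal N$ modulo at most $\beta$ distinct primes whose product is at least $2^\beta$, and apply the Chinese remainder theorem.

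Below, $C$ is a large absolute constant. Terms $\log\phi$ in $H$ cost only a polynomial factor, because $(1+\frac{\log\phi}n)^{2n}\le\phi^3$.

**The deterministic algorithm.** Put $Q=\max\{2^n,8n\nu,C\beta\}$. By Chebyshev's estimates, the primes in $(Q,2Q]$ have product at least $2^\beta$. We find them by a sieve. For each such prime, $p=O^*(2^n\nu)$ and $\lambda=O(L)$. So (6) gives
$$H/n=O\Bigl(L^2\bigl(1+\tfrac{\log\phi}n\bigr)\Bigr).$$

Fix $c_1,\dots,c_n$ one at a time. At each step, try all $p$ values and keep the one with the smallest computed conditional expectation of $\Psi$. The true conditional expectation grows by at most $\frac1{4n}$ per step. At the end, $\Psi(c)\le\frac12$, so $c$ is $H$-good.

This takes $np$ applications of Lemma 5(3), followed by one application of Lemma 4. The total time is $O^*\bigl(\nu^2\cdot O(L)^{4n}\bigr)$.

**The randomized algorithm.** Put $Q=\max\{\Delta,8n\nu,C\beta^2\}$. Sample integers from $(Q,2Q]$ and test them for primality [1] until $\beta$ distinct primes are found. This takes expected polynomial time. Now $\lambda\le4$, so
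$$H/n=O\Bigl(L\bigl(1+\tfrac{\log\phi}n\bigr)\Bigr).$$

For each prime, draw $c$ uniformly and compute $\Psi(c)$ with error at most $\frac18$. Accept $c$ if the computed value is at most $\frac34$, and otherwise draw again. Every accepted vector is $H$-good. By Markov's inequality, a draw is accepted with probability at least $\frac35$.

Together with Lemma 4, the expected time is $O^*\bigl(\nu\cdot O(L)^{2n}\bigr)$. Theorem 1 is proved. ∎

## Appendix A. Proof of Theorem 3

### A.1 Encoding a finite set by eight triangles

**Lemma 6.** *Let $U\ge2$ and $S\subseteq\{0,\dots,U-1\}$. In time polynomial in $|S|$ and $\log U$, one can construct numbers $\epsilon_1,\dots,\epsilon_8\in\{\pm1,\pm3\}$ and positive integers $\alpha_s,\beta_s,\gamma_s,\gamma_s'$ of $O((|S|+1)\log U)$ bits with the following property. For every integer $0\le x<U$,*
$$[x\in S]=\sum_{s=1}^8\epsilon_s\cdot\bigl|\{(y,y')\in\mathbb Z^2:\ y'\ge1,\ \alpha_sy'\le\beta_sy,\ y\le\gamma_sx+\gamma_s'\}\bigr|.$$

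*Proof.* **A formula for floor sums.** Given integers $a_1,\dots,a_q\ge2$, define
$$r_{q+1}=0,\qquad r_q=1,\qquad r_{j-1}=a_jr_j-r_{j+1}.$$
Then $r_0>\dots>r_q$. For $\tau\ge0$ and $0\le j\le q$, put
$$f_j=\lfloor r_j\tau\rfloor,\qquad\theta_j=r_j\tau-f_j,\qquad W_j=\sum_{y=1}^{f_j}\Bigl\lfloor\frac{y\,r_{j+1}}{r_j}\Bigr\rfloor.$$
Note that $W_q=0$, and that $W_0$ counts the integer pairs with $y'\ge1$, $r_0y'\le r_1y$ and $y\le r_0\tau$.

For $1\le j\le q$, split the integer pairs $(y,y')\in[1,f_{j-1}]\times[1,f_j]$ into two classes. There are $W_{j-1}$ pairs with $y'/r_j\le y/r_{j-1}$. The number of the remaining pairs is
$$\sum_{y'=1}^{f_j}\Bigl(\Bigl\lceil\frac{y'r_{j-1}}{r_j}\Bigr\rceil-1\Bigr)=a_j\binom{f_j+1}2-W_j-f_j.$$
The two classes together contain $f_{j-1}f_j$ pairs. Summing over $j$, we get
$$W_0=\sum_{j=1}^q\Bigl(f_{j-1}f_j+f_j-\frac{a_j}2f_j(f_j+1)\Bigr).$$

Suppose that $\theta_0=0$, and substitute $f_j=r_j\tau-\theta_j$. The coefficient of $\tau\theta_j$ is $a_jr_j-r_{j-1}-r_{j+1}=0$. Hence
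$$W_0=P_a(\tau)+\sum_{j=1}^q\Bigl(\theta_{j-1}\theta_j-\theta_j+\frac{a_j}2\,\theta_j(1-\theta_j)\Bigr),\tag{7}$$
where $P_a$ is a polynomial of degree at most two that depends only on $a_1,\dots,a_q$.

**The choice of the sequence.** Let $S=\{s_1,\dots,s_{q-1}\}$ and $M=3U+1$. Put $v_0=v_{q+1}=0$, $v_q=1$, and $v_j=1-M(3s_j+3)$ for $1\le j<q$. The numbers $v_1,\dots,v_q$ are units modulo $M^2$. So we can choose $a_j\in[2,M^2+1]$ with
$$a_jv_j\equiv v_{j-1}+v_{j+1}\pmod{M^2}.$$
Define a second sequence by $a_j'=a_j+M^2$ for $j<q$ and $a_q'=a_q$. For both sequences, downward induction gives $r_j\equiv v_j\pmod{M^2}$. In particular, $M^2$ divides $r_0$. Also, $r_0\le(2M^2+1)^q$.

For an integer $0\le z\le3U$, take $\tau=(Mz+1)/M^2$. The two sequences have the same numbers $\theta_j$, and $\theta_0=0$. For $1\le j<q$,
$$\theta_j\equiv\zeta_j:=\frac{M(z-3s_j-3)+1}{M^2}\pmod1.$$
Since $|\zeta_j|<1$, we have $\theta_j(1-\theta_j)=|\zeta_j|-\zeta_j^2$.

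Let $V(z)$ be the value of $W_0$ for $a'$ minus its value for $a$. By (7),
$$V(z)=P(z)+\frac12\sum_{j<q}\bigl|M(z-3s_j-3)+1\bigr|$$
for a polynomial $P$ of degree at most two.

**The third difference.** Consider the four points $z=3x,\dots,3x+3$. If $x\ne s_j$, the $j$-th absolute value is a linear function of $z$ on these points. If $x=s_j$, it differs from a linear function only at $z=3x+3$, where it is larger by $2$. Therefore
$$V(3x+3)-3V(3x+2)+3V(3x+1)-V(3x)=[x\in S].$$
The left-hand side combines eight values of $W_0$. In each of them, $r_0\tau=(r_0/M^2)(Mz+1)$ is an affine function of $x$ with positive integer coefficients. ∎

### A.2 The reduction

Put $g=\lceil N/t\rceil$. Add zero weights until there are $gt$ items, which multiplies the number of solutions by $2^{gt-N}$. Index the items by pairs $(i,j)$ with $1\le i\le g$ and $0\le j<t$. Let $\sigma_{ij}\in\{0,1\}$ indicate the chosen subset.

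Write the weights and the target in base $E=2^t$, using $r=O(N/t)$ digits. Denote their $l$-th digits by $w_{ij,l}$ and $w_l$, and put $d_l=\sum_{i,j}w_{ij,l}\,\sigma_{ij}$. The subset is a solution if and only if there are integer carries $\kappa_1,\dots,\kappa_{r-1}$ such that
$$d_l+\kappa_l=w_l+E\kappa_{l+1}\quad(0\le l<r),\qquad\kappa_0=\kappa_r=0.\tag{8}$$
These carries are unique.

Put $Z=gtE$ and $U=Z^t$. Pack the $i$-th group of items into one integer $x_i=\sum_j\sigma_{ij}Z^j$. Its possible values form a set $S\subseteq\{0,\dots,U-1\}$ with $|S|=2^t$.

Let $\mu_{il}=\sum_jw_{ij,l}Z^{t-1-j}$. Expand $\sum_i\mu_{il}x_i$ in powers of $Z$. Every coefficient lies in $[0,Z)$, and the coefficient of $Z^{t-1}$ is $d_l$. So $d_l$ and two auxiliary integers $e_l,e_l'$ are uniquely determined by
$$\sum_i\mu_{il}x_i=e_l+Z^{t-1}d_l+Z^te_l',\qquad0\le e_l\le Z^{t-1}-1,\qquad0\le d_l\le Z-1.\tag{9}$$

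Thus the number of solutions is the sum of $\prod_i[x_i\in S]$ over all integer solutions of (8), (9) and $0\le x_i\le U-1$. Expand each factor by Lemma 6, using new variables $y_i,y_i'$. The result is a linear combination of the integer point counts of $8^g$ polyhedra.

Each polyhedron has $n=3g+4r-1$ variables. Counting an equation as two inequalities, it has $5g+8r\le2n$ inequalities. It is bounded, because $x_i,y_i,y_i',e_l,d_l$ are bounded and the other variables are determined by the equations. Its coefficients have
$$O(2^t\log U)=O\bigl(2^t\,t\,(t+\log N)\bigr)=O(4^t\log N)$$
bits. The whole construction takes time $2^{O(t+N/t)}\operatorname{poly}(N)$. ∎

## References

[1] M. Agrawal, N. Kayal, N. Saxena. PRIMES is in P. *Ann. of Math.* 160 (2004).

[2] D. Avis, K. Fukuda. A pivoting algorithm for convex hulls and vertex enumeration of arrangements and polyhedra. *Discrete Comput. Geom.* 8 (1992).

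[3] W. Banaszczyk. New bounds in some transference theorems in the geometry of numbers. *Math. Ann.* 296 (1993).

[4] A. Barvinok. A polynomial time algorithm for counting integral points in polyhedra when the dimension is fixed. *Math. Oper. Res.* 19 (1994).

[5] A. Barvinok. *Integer Points in Polyhedra.* European Mathematical Society, 2008.

[6] M. Brion. Points entiers dans les polyèdres convexes. *Ann. Sci. École Norm. Sup.* 21 (1988).

[7] M. Brion, M. Vergne. Residue formulae, vector partition functions and lattice points in rational polytopes. *J. Amer. Math. Soc.* 10 (1997).

[8] P. Cassou-Noguès. Valeurs aux entiers négatifs des fonctions zêta et fonctions zêta $p$-adiques. *Invent. Math.* 51 (1979).

[9] D. Dadush, A. Dürr, T. Hamm, J. Schmidt, K. Węgrzycki. A simple algorithm for counting solutions to integer programs. arXiv:2610.19200.

[10] D. Dadush, F. Eisenbrand, T. Rothvoss. From approximate to exact integer programming. IPCO 2023; arXiv:2211.03859.

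[11] D. Dadush, G. Kun. Lattice sparsification and the approximate closest vector problem. arXiv:1212.6781.

[12] D. Dadush, C. Peikert, S. Vempala. Enumerative lattice algorithms in any norm via M-ellipsoid coverings. FOCS 2011; arXiv:1011.5666.

[13] G. Dakhno, D. Gribanov, N. Kasianov, A. Kats, A. Kupavskii, N. Kuz'min, S. Moiseev. Polynomial and hyperplane avoidance over the integers with applications to integer-point counting. arXiv:2411.07030.

[14] R. Diaz, S. Robins. The Ehrhart polynomial of a lattice polytope. *Ann. of Math.* 145 (1997).

[15] D. Gribanov, D. Malyshev, P. Pardalos, N. Zolotykh. A new and faster representation for counting integer points in parametric polyhedra. arXiv:2310.13788.

[16] D. Gribanov, I. Shumilov, D. Malyshev, N. Zolotykh. Faster algorithms for sparse ILP and hypergraph multi-packing/multi-cover problems. *J. Global Optim.* 89 (2024).

[17] V. Guruswami, D. Micciancio, O. Regev. The complexity of the covering radius problem. *Comput. Complexity* 14 (2005).

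[18] R. Kannan. Minkowski's convex body theorem and integer programming. *Math. Oper. Res.* 12 (1987).

[19] D. Knuth. Notes on generalized Dedekind sums. *Acta Arith.* 33 (1977).

[20] D. Micciancio, P. Voulgaris. A deterministic single exponential time algorithm for most lattice problems based on Voronoi cell computations. *SIAM J. Comput.* 42 (2013).

[21] D. Nguyen, I. Pak. Short Presburger arithmetic is hard. FOCS 2017; arXiv:1708.08179.

[22] OpenAI. The exponential time hypothesis is false. Preprint, as cited in arXiv:2611.17311.

[23] V. Reis, T. Rothvoss. The subspace flatness conjecture and faster integer programming. FOCS 2023.

[24] C. A. Rogers. A note on coverings and packings. *J. London Math. Soc.* 25 (1950).

[25] M. Skriganov. Ergodic theory on $SL(n)$, Diophantine approximations and anomalies in the lattice point problem. *Invent. Math.* 132 (1998).

[26] I. Sloan, A. Reztsov. Component-by-component construction of good lattice rules. *Math. Comp.* 71 (2002).

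[27] G. Xin, Z. Zhang. Polynomial-time lattice-point counting without Barvinok decomposition. arXiv:2608.11709.
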